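\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,mathrsfs}

\newtheorem{Pro}{Proposition}[subsection]
\newtheorem{Le}[Pro]{Lemma}
\newtheorem{The}[Pro]{Theorem}
\newtheorem{Co}[Pro]{Corollary}
\theoremstyle{definition}
\newtheorem{De}[Pro]{Definition}
\theoremstyle{remark}
\newtheorem{Exm}[Pro]{Example}

\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\cB}{{\mathscr B}}
\newcommand{\cC}{{\mathscr C}}
\newcommand{\cD}{{\mathscr D}}
\newcommand{\cE}{{\mathscr E}}
\newcommand{\cN}{{\mathscr N}}
\newcommand{\cP}{{\mathscr P}}
\newcommand{\cS}{{\mathscr S}}
\newcommand{\cT}{{\mathscr T}}
\newcommand{\cU}{{\mathscr U}}
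\newcommand{\cX}{{\mathscr X}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbS}{{\mathbb S}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\Sp}{{\mathrm{Sp}}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\xto}[1]{\xrightarrow{#1}}

\begin{document}

\title{Strengthening equivalences of homotopy categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Baues's computation of the algebra of secondary cohomology operations
\cite{Baues} uses a homotopy category together with its tracks. The
tracks are classified by an element of the third cohomology of the
homotopy category \cite{BD}, and Baues, Jibladze and Pirashvili
\cite{BJP} used this class to replace weak products by strong ones.
Tracks are only the first layer of an infinite hierarchy. For
Eilenberg--Mac Lane spectra the whole hierarchy is the algebra of all
higher cohomology operations, at which the program of \cite{BJ} is
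aimed. The purpose of this paper is to find out how much of this
hierarchy is additional information. We prove that for the stable
homotopy category, and for many others, the triangulated structure
already determines all of it. We first need some terminology.

In the stable case the hierarchy of tracks is recorded by a stable
$\infty$-category $\cC$. Its homotopy category $h\cC$ is triangulated,
and we write $[X,Y]$ for its groups of morphisms. An \emph{exact
equivalence} $\Phi:h\cC\to h\cD$ is an equivalence of categories,
together with an isomorphism $\Phi\Sigma\cong\Sigma\Phi$, which preserves
distinguished triangles. A \emph{lift} of $\Phi$ is an equivalence of
$\infty$-categories $F:\cC\to\cD$ together with an isomorphism
$hF\cong\Phi$.

We call $\cC$ \emph{deep} if all the groups $[X,Y]$ are finite and, for
every nonzero map $f:Y\to Z$ and every object $W$, there is a map
$u:N\to Y$ with
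$$
[W,N]=0\qquad\text{and}\qquad fu\ne0 .
$$
This condition involves only the additive category $h\cC$.

Our main theorem (Theorem \ref{main}) says that \emph{if $\cC$ or
$\cC\op$ is deep, then every exact equivalence $h\cC\to h\cD$ has a
lift, and the lift is unique up to equivalence}. Here $\cD$ is an
arbitrary stable $\infty$-category. Natural transformations between
exact equivalences can be lifted as well. Among the consequences are the
following.
\begin{itemize}
\item The homotopy category of finite spectra has no exotic
self-equivalences: every exact self-equivalence is isomorphic to some
$\Sigma^n$. Its graded centre is $\pi_*\bbS$ (Corollary \ref{sphere}).
\item For every finite group $G$ the genuine $G$-equivariant stable
homotopy category is rigid, with no localization: it has a unique
presentable stable model (Corollary \ref{rigid}).
\item The triangulated categories of perfect modules over $MU$, over
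$BP$ and over spherical group rings of finite type determine these ring
spectra up to Morita equivalence and completion (Theorem \ref{rings}).
\item The algebra of all higher stable cohomology operations mod $p$ is
determined by the triangulated category of finite Postnikov systems
(Corollary \ref{operations}).
\end{itemize}

The closest earlier result is Schwede's rigidity theorem
\cite{Schwede}: a stable model category whose homotopy category is
exactly equivalent to that of spectra is Quillen equivalent to spectra.
Its proof constructs a functor by the universal property of spectra, and
shows that this functor is an equivalence by calculations with Toda
brackets. It does not identify that functor with the given equivalence.
Roitzheim \cite{Roitzheim} proved rigidity of $K$-local spectra at the
prime $2$. Patchkoria \cite{Patchkoria} proved an equivariant rigidity
theorem at the prime $2$, for equivariant models and equivalences which
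respect the orbits. For derived categories, uniqueness of models is known
in great generality \cite{LO,CNS}, and Orlov \cite{Orlov} lifted exact
equivalences for smooth projective varieties. Those arguments use
generators without higher homotopy, which spectra do not have. Some
hypothesis is certainly needed, as the examples in
\cite{Schlichting,PP} show. Our proof uses no calculation in the stable
stems.

To see where the tracks are hidden, take for $\cC$ the finite torsion
spectra. A morphism between two arrows $X\to Y$ and $X'\to Y'$ is a
square together with a track. It induces a map of cones, but maps of
cones do not in general correspond to such squares. Now replace $Y$ by a
high Postnikov section $P_nY$. This does not change the maps out of $X$.
On the other hand, by a theorem of Margolis and Lin \cite{Margolis,Lin}
there are no nonzero maps from $P_nY$ to a finite spectrum. As a result
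the cone of $X\to P_nY$ remembers the arrow, and maps between such cones
are exactly the squares with tracks. So tracks become ordinary maps.
Deepness is what is needed to carry this out in general. It passes to the
category of arrows, so the argument can be repeated for cubes of every
dimension.

Several ingredients come from elsewhere. Testing maps against distant
objects resembles the use of ample sequences in \cite{Orlov}. Homotopy
categories of cubical diagrams were used as a substitute for a model by
Keller \cite{Keller}. The passage from diagrams to functors through a
localization is as in \cite{Renaudin,Arlin}. Ultraproducts of stable
$\infty$-categories were studied in \cite{BSS}, and ind-objects without
phantom maps in \cite{CS,Krause}. The new step is the recovery of the
category of arrows from the homotopy category.

We always assume that a model $\cD$ exists, and for categories with
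infinite sums we identify the given equivalence only on compact objects.
In particular we do not prove Margolis's uniqueness conjecture, in which
no model is assumed.

\section{Stable $\infty$-categories and their ind-objects}

\subsection{Homotopy categories, tracks and arrows}\label{arrows}

We use quasi-categories and the basic results of \cite{HTT,HA}. All
$\infty$-categories are essentially small, except for ind-completions
and categories of all spectra or modules. In a stable $\infty$-category
$\map(X,Y)$ denotes the mapping spectrum, and $Y/N$ denotes the cofibre
of a map $N\to Y$. A \emph{stable subcategory} is a full subcategory
closed under equivalences, shifts and cofibres. We say that $\cC$ is
\emph{Hom-finite} if all the groups $[X,Y]$ are finite. An exact functor
$F$ is an equivalence as soon as $hF$ is one.

The fundamental groupoids of the mapping spaces of $\cC$ form an abelian
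track theory. It is a linear track extension of $h\cC$ by the bifunctor
$[\Sigma-,-]$, so it has a characteristic class
$$
\Ch(\cC)\in H^3(h\cC;[\Sigma-,-]),
$$
the universal Toda bracket; see \cite{BD,BJP}.

Let $\cC^{[1]}$ be the stable $\infty$-category of arrows
$a=(a_0\to a_1)$ in $\cC$. For two arrows there is a natural exact
sequence
\begin{equation}\label{square}
[\Sigma a_0,b_1]\to[a,b]\to[a_0,b_0]\oplus[a_1,b_1].
\end{equation}
The functor $c:\cC\to\cC^{[1]}$, $cX=(X\xto{\id}X)$, is fully faithful.
It has the right adjoint $a\mapsto a_0$ and the left adjoint
$a\mapsto a_1$. The composite $ca_0\to a\to ca_1$ of counit and unit is
obtained by applying $c$ to the map $a_0\to a_1$. There are cofibre
sequences
$$
(0\to a_1)\to a\to(a_0\to0),\qquad (0\to X)\to cX\to(X\to0).
$$
Hence $\cC^{[1]}$ is generated, as a stable subcategory of itself, by any
two of the three classes of objects $cX$, $(X\to0)$ and $(0\to X)$.

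\subsection{Preliminaries on inverse systems}

An inverse system of sets $(A_i)$ over a directed poset will be called
\emph{essentially finite} if for each $i$ there is a $j\ge i$ such that
$A_j\to A_i$ has finite image. This property is invariant under
isomorphism of pro-objects.

\begin{Le}\label{inverse}
\begin{itemize}
\item[i)] An essentially finite system of nonempty sets has nonempty
limit.
\item[ii)] Let $A'\to A\to A''$ be an exact sequence of systems of
abelian groups. If $A'$ and $A''$ are essentially finite, then so is $A$.
\item[iii)] Let $(E_i)$ be an inverse system of spectra such that all
the systems $(\pi_nE_i)$ are essentially finite. Then
$\pi_n\lim E_i\cong\lim\pi_nE_i$.
\end{itemize}
\end{Le}

\begin{proof}
In an essentially finite system the images of the $A_j$ in $A_i$
stabilize to a finite set $A_i^\infty$, and the inclusion
$A^\infty\subset A$ is an isomorphism of pro-objects. So i) follows from
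the case of finite sets. The higher limits of a system of finite groups
vanish \cite{Jensen}. Hence in iii) the Bousfield--Kan spectral sequence
is concentrated on the zero line, which proves iii).

For ii), given $i$, choose $j$ such that $A'_j\to A'_i$ has finite image,
and then $k$ such that $A''_k\to A''_j$ has finite image. The image of
$A_k$ in $A_j$ is covered by finitely many cosets of the image of $A'_j$.
So its image in $A_i$ is finite.
\end{proof}

\subsection{Ultrapowers}

Let $\cU$ be an ultrafilter on a set $I$. The \emph{ultrapower} of an
$\infty$-category $\cC$ is the filtered colimit of simplicial sets
$$
\cC^\cU=\colim_{U\in\cU}\ \prod_U\cC .
$$
Passage to homotopy categories commutes with products and filtered
colimits. Thus $h(\cC^\cU)$ is the ordinary ultrapower of $h\cC$. Its
objects and morphisms are families indexed by $I$, two families being
identified when they agree on a set in $\cU$.

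If $\cC$ is stable, then so is $\cC^\cU$. A triangle in it is
distinguished if and only if its components are distinguished on a set in
$\cU$. Consequently an exact equivalence $\Phi:h\cC\to h\cD$ induces an
exact equivalence $\Phi^\cU:h(\cC^\cU)\to h(\cD^\cU)$. A finite set is
its own ultrapower. So if $\cC$ is Hom-finite, the diagonal
$\cC\to\cC^\cU$ is fully faithful, and we regard it as an inclusion.

\begin{Le}\label{compact}
Let $\cD$ be a Hom-finite stable $\infty$-category and let $P$ be a
poset.
\begin{itemize}
\item[i)] Let $d:P\to h\cD$ be a functor. Suppose that its restriction to
each finite subposet $Q$ is isomorphic to $hz_Q$ for some $z_Q:Q\to\cD$.
Then $d\cong hz$ for some $z:P\to\cD$.
\item[ii)] Let $z,z':P\to\cD$ be functors and let $t_p\in[z_p,z'_p]$ for
$p\in P$. Suppose that over each finite subposet the $t_p$ are the
components of a morphism of diagrams. Then they are the components of a
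morphism $z\to z'$.
\end{itemize}
\end{Le}

\begin{proof}
Let $I$ be the set of finite subsets of $P$. Let $\cU$ be an ultrafilter
containing the sets $\{Q\mid Q\supset Q_0\}$ for all $Q_0\in I$. Each
simplex of the nerve of $P$ lies in some $Q_0$. So the family $(z_Q)$
defines a simplicial map $z:P\to\cD^\cU$. The isomorphisms
$hz_Q\cong d|_Q$ define an isomorphism $hz\cong d$ of functors to
$h(\cD^\cU)$. In particular $z$ takes values in the essential image of
the full subcategory $\cD$. This proves i).

In the same way the morphisms given in ii) define a map
$P\times[1]\to\cD^\cU$ from $z$ to $z'$, with components $t_p$. It takes
values in $\cD$.
\end{proof}

\subsection{Tame ind-objects}

Let $\cB$ be a stable $\infty$-category and let $\Mod(h\cB)$ be the
category of additive functors from $h\cB\op$ to abelian groups. Put
$$
y:h\Ind(\cB)\to\Mod(h\cB),\qquad yM=[-,M]|_{h\cB}.
$$
Every ind-object has a \emph{presentation} $M=\colim M_i$, with
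$M_i\in\cB$, over a directed poset. Then $yM=\colim yM_i$. Every cofibre
sequence of ind-objects is a directed colimit of cofibre sequences in
$\cB$, because $\Ind(\cB^{[1]})\simeq\Ind(\cB)^{[1]}$. For these facts
see \cite[\S5.3]{HTT}.

An additive functor $\Psi:h\cB\to h\cB'$ extends to a colimit preserving
functor $\Psi_!:\Mod(h\cB)\to\Mod(h\cB')$. Natural transformations extend
likewise. For an exact functor $F:\cB\to\cB'$ one has
$y\circ\Ind(F)\cong(hF)_!\circ y$. In particular
$y\Sigma\cong\Sigma_!y$.

\begin{De}
A pair $(M,M')$ of ind-objects is \emph{tame} if, for a presentation
$M=\colim M_i$, all the systems $([M_i,\Sigma^nM'])_i$, $n\in\bbZ$, are
essentially finite. A stable subcategory of $\Ind(\cB)$ is \emph{tame} if
all pairs of its objects are tame.
\end{De}

The system $(M_i)$, as an ind-object of the ordinary category $h\cB$, is
determined by the functor $yM$. Hence the pro-group
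$([M_i,\Sigma^nM'])_i$ can be computed from any directed system in $h\cB$
with colimit $yM$. In particular tameness does not depend on the
presentation.

\begin{Le}\label{tame}
If $(M,M')$ is tame, then $y:[M,M']\to\Hom(yM,yM')$ is bijective. If all
pairs from a class $\cS$ of ind-objects are tame, then the stable
subcategory generated by $\cS$ is tame.
\end{Le}

\begin{proof}
By Lemma \ref{inverse} iii) both groups are $\lim[M_i,M']$. By Lemma
\ref{inverse} ii) tameness is preserved by cofibres in either variable.
\end{proof}

\begin{Pro}\label{transport}
Let $\Psi:h\cB\to h\cB'$ be an exact equivalence. Let
$\cE\subset\Ind(\cB)$ and $\cE'\subset\Ind(\cB')$ be tame stable
subcategories, generated by classes $\cS$ and $\cS'$. Suppose that
$\Psi_!(y\cS)=y\cS'$ up to isomorphism. Then there is an exact
equivalence $\bar\Psi:h\cE\to h\cE'$ with $y\bar\Psi\cong\Psi_!y$.
\end{Pro}

\begin{proof}
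Let $M\xto fM'\xto gM''\xto w\Sigma M$ be a cofibre sequence in $\cE$.
Suppose we are given $P,P'\in\cE'$ and isomorphisms
$\alpha:\Psi_!yM\to yP$ and $\alpha':\Psi_!yM'\to yP'$. By Lemma
\ref{tame} the map $\Psi_!yf$ corresponds to a map $f':P\to P'$. Complete
it to a cofibre sequence $P\xto{f'}P'\xto{g'}P''\xto{w'}\Sigma P$ in
$\cE'$. We claim that there is an isomorphism
$\alpha'':\Psi_!yM''\to yP''$ which completes $\alpha,\alpha'$ to an
isomorphism of triangles in $\Mod(h\cB')$.

Write the first sequence as a directed colimit of cofibre sequences
$M_i\to M'_i\to M''_i\to\Sigma M_i$ in $\cB$. Applying $\Psi$ gives a
directed system of distinguished triangles in $h\cB'$. The isomorphisms
$\alpha,\alpha'$ give compatible maps $\alpha_i:\Psi M_i\to P$ and
$\alpha'_i:\Psi M'_i\to P'$ in $h\Ind(\cB')$, and
$f'\alpha_i=\alpha'_i\Psi(f_i)$. Let $S_i\subset[\Psi M''_i,P'']$ be the
set of those $\gamma$ for which
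$$
\gamma\,\Psi(g_i)=g'\alpha'_i,\qquad w'\gamma=(\Sigma\alpha_i)\,\Psi(w_i).
$$
It is nonempty, since both triangles are distinguished. The $S_i$ form an
inverse system.

In the exact sequence
$$
[\Sigma\Psi M_i,P'']\to[\Psi M''_i,P'']\to[\Psi M'_i,P'']
$$
the outer systems are essentially finite. Indeed $(\Psi M_i)$ and
$(\Psi M'_i)$ have colimits $yP$ and $yP'$, and the pairs $(P,P'')$ and
$(P',P'')$ are tame. By Lemma \ref{inverse} the middle system is
essentially finite and $\lim S_i$ is nonempty. An element of this limit
is a morphism $\alpha''$ completing $\alpha,\alpha'$ to a morphism of
triangles. Evaluated at any object of $\cB'$, both triangles give long
exact sequences. So $\alpha''$ is an isomorphism by the five lemma, and
the claim is proved.

Consider the objects $M\in\cE$ for which $\Psi_!yM$ is isomorphic to some
$yP$ with $P\in\cE'$. They include $\cS$ and are closed under shifts. By
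the claim they are closed under cofibres, so they exhaust $\cE$. Since
$y$ is fully faithful on $h\cE$ and $h\cE'$, we obtain a fully faithful
functor $\bar\Psi$ with $y\bar\Psi\cong\Psi_!y$. It inherits a suspension
isomorphism from $\Psi_!$, and it is exact by the claim. Its essential
image is a triangulated subcategory containing $\cS'$, hence it is all of
$h\cE'$.
\end{proof}

\section{Deep categories}

\subsection{Definition and examples}

\begin{De}
An additive category is \emph{deep} if its groups of morphisms are finite
and, for every nonzero $f:Y\to Z$ and every object $W$, there is a
$u:N\to Y$ with $[W,N]=0$ and $fu\ne0$. A stable $\infty$-category $\cC$
is deep if $h\cC$ is.
\end{De}

In a triangulated category call a map $Y\to Y'$ \emph{$W$-separating} if
its fibre $N$ satisfies $[W,N]=0$ and the induced map $[Y',W]\to[Y,W]$ is
zero. The second condition says that $[Y,W]\to[N,W]$ is injective. A
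Hom-finite triangulated category is deep if and only if for all $Y$ and
$W$ there is a $W$-separating map out of $Y$. Indeed, if the category is
deep, take for $N\to Y$ the sum of maps detecting the finitely many
nonzero elements of $[Y,W]$. For the converse use a
$(W\oplus Z)$-separating map.

Let $\Lambda$ be $\bbZ$ or $\bbZ_{(p)}$. Ring spectra are associative,
that is, $E_1$-rings. We call a ring spectrum $R$ \emph{admissible} if it
is connective, its homotopy groups are finitely generated
$\Lambda$-modules, and
\begin{equation}\label{lin}
\map(H\bbF_\ell,R)=0\qquad\text{for all primes }\ell .
\end{equation}
Let $\Perf(R)$ be the $\infty$-category of perfect right $R$-modules. For
a stable $\infty$-category $\cC$ let $\cC_t$ be the stable subcategory of
\emph{torsion} objects, those whose identity has finite order.

\begin{Exm}\label{admissible}
A $p$-local spectrum is \emph{harmonic} if it is local with respect to
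$\bigvee_{0\le n<\infty}K(n)$. The spectrum $H\bbF_p$ is acyclic for all
these $K(n)$. So \eqref{lin} holds whenever the localizations of $R$ at
all primes are harmonic. Finite spectra, $BP$ and $MU$ have this property
by \cite[\S4]{Ravenel}, and all suspension spectra have it by \cite{HR}.
For finite spectra \eqref{lin} goes back to \cite{Margolis,Lin}. Thus
$\bbS$, $\bbS_{(p)}$, $MU$ and $BP$ are admissible. So is
$\Sigma^\infty_+G$ for every topological group $G$ with finitely many
cells in each dimension.

Let $G$ be a finite group. The $\infty$-category $\Sp^G$ of genuine
$G$-spectra is that of modules over
$R_G=\End(\bigoplus_H\Sigma^\infty_+G/H)$, see \cite{SS}. By the tom
Dieck splitting \cite[Ch.~V]{LMS}, the spectrum $R_G$ is a finite sum of
spectra $\Sigma^\infty_+BK$ with $K$ finite. Hence $R_G$ is admissible
and $\pi_iR_G$ is finite for $i>0$. Moreover $\pi_0R_G\otimes\bbQ$ is
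semisimple, since its modules are the rational Mackey functors
\cite[Appendix~A]{GM}.
\end{Exm}

\begin{Pro}\label{perfdeep}
If $R$ is admissible, then $\Perf(R)_t$ is deep.
\end{Pro}

\begin{proof}
The groups of morphisms are finitely generated torsion $\Lambda$-modules,
hence finite. Let $f:Y\to Z$ be nonzero and let $W$ be given. Since $W$
is perfect, there is an $n$ such that $[W,N]=0$ for all
$(n-1)$-connective modules $N$.

The module $T=\tau_{<n}Y$ has finitely many nonzero homotopy groups, all
finite. So as a spectrum it is built from finitely many shifts of the
$H\bbF_\ell$. As a spectrum, $Z$ lies in the thick subcategory generated
by $R$. By \eqref{lin} the spectrum $\map_\bbS(T,Z)$ vanishes, and hence
so does $\map_\bbS(T\wedge A,Z)$ for every spectrum $A$. The bar
resolution of $T$ now gives $\map_R(T,Z)=0$. Therefore $f$ is nonzero on
$M=\tau_{\ge n}Y$.

Choose $m\ne0$ with $m\cdot\id_Y=0$. Then $m\cdot\id_M=0$, so
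$\Sigma^{-1}M/m\to M$ is a split epimorphism. Write $M$ as a directed
colimit of $n$-connective perfect modules $M_i$. Then $\Sigma^{-1}M/m$ is
the colimit of the $(n-1)$-connective torsion perfect modules
$N_i=\Sigma^{-1}M_i/m$. The groups $[\Sigma^kN_i,Z]$ are finite. So by
Lemma \ref{inverse} iii) the map $f$ is nonzero on some $N_i$.
\end{proof}

Let $\cP_p$ be the $\infty$-category of spectra with finitely many
nonzero homotopy groups, all of them finite $p$-groups. These are the
finite Postnikov systems built from $H\bbF_p$.

\begin{Pro}\label{postdeep}
The $\infty$-category $\cP_p\op$ is deep.
\end{Pro}

\begin{proof}
It is Hom-finite because the Steenrod algebra is of finite type. Let
$f:Z\to Y$ be a nonzero map in $\cP_p$ and let $W\in\cP_p$. We need a map
$u:Y\to N$ in $\cP_p$ with $[N,W]=0$ and $uf\ne0$.

Choose $n$ such that $\pi_iW=0$ for $i>n$. Killing the lowest homotopy
group repeatedly by a Moore spectrum, we find a finite $p$-torsion
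spectrum $K$ and a map $K\to Y$ with $n$-connected cofibre $Q$. By
\eqref{lin} for the sphere, $[Z,K]=0$. So the composite $Z\to Y\to Q$ is
nonzero. The spectra $\tau_{\le m}Q$ lie in $\cP_p$, and
$[Z,Q]=\lim_m[Z,\tau_{\le m}Q]$ by Lemma \ref{inverse} iii). Take
$N=\tau_{\le m}Q$ with $m$ large.
\end{proof}

\subsection{Arrows in a deep category}

\begin{Pro}\label{arrowdeep}
If $\cC$ is deep, then so is $\cC^{[1]}$.
\end{Pro}

\begin{proof}
Hom-finiteness follows from \eqref{square}. Let $a$ and $b$ be arrows. We
construct a $b$-separating map out of $a$. Put
$$
W=b_0\oplus b_1\oplus\Sigma b_0\oplus\Sigma^{-1}b_1 .
$$
The objects $N$ with $[W,N]=0$ are closed under extensions. So if a map
with such a fibre is followed by a $W$-separating map, the composite is
$W$-separating.

Choose a $W$-separating map $a_0\to a_0'$. Then choose a $W$-separating
map from the pushout $a_1\sqcup_{a_0}a'_0$ to an object $a'_1$. This
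gives a morphism $a\to a'$ with both components $W$-separating. In the
same way construct $a'\to a''$. Let $n$ be the fibre of $a\to a''$. Then
$[W,n_0]=[W,n_1]=0$, so $[b,n]=0$ by \eqref{square}.

Let $a''\to b$ be any morphism. Its restriction to $a'$ has zero
components. By \eqref{square} this restriction comes from an element of
$[\Sigma a'_0,b_1]$. That element dies in $[\Sigma a_0,b_1]$, because
$\Sigma^{-1}b_1$ is a summand of $W$. Hence $[a'',b]\to[a,b]$ is zero.
\end{proof}

\subsection{Compatibility with suspension}

In a deep category compatibility with suspension is automatic.

\begin{Le}\label{epsilon}
Let $\cT$ be a deep triangulated category and let $\varepsilon$ be a
natural endomorphism of its identity functor. Suppose that for every
distinguished triangle $N\xto uY\xto vY'\xto w\Sigma N$ there is a map
$k:Y'\to Y'$ with $kv=v$ and $wk=\varepsilon_{\Sigma N}w$. Then
$\varepsilon=\id$.
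\end{Le}

\begin{proof}
Given $Y$, choose a triangle in which $v$ is $Y$-separating. By
naturality $w(k-\varepsilon_{Y'})=0$. So $k-\varepsilon_{Y'}=v\varphi$
for some $\varphi:Y'\to Y$. Composing with $v$ gives
$v(\id-\varepsilon_Y)=v\varphi v$. Now $\varphi v=0$, since $v$ is
$Y$-separating. Also $v_*:[Y,Y]\to[Y,Y']$ is injective, since $[Y,N]=0$.
Thus $\varepsilon_Y=\id$.
\end{proof}

\begin{Pro}\label{exact}
Let $\cC$ be deep and let $\Phi:h\cC\to h\cD$ be an exact equivalence.
Let $F:\cC\to\cD$ be any functor with a natural isomorphism
$hF\cong\Phi$. Then $F$ is an equivalence, and the isomorphism is
compatible with suspension.
\end{Pro}

\begin{proof}
The functor $F$ preserves zero objects, so there is a canonical natural
map $\sigma_X:\Sigma FX\to F\Sigma X$. Let
$\phi_X:F\Sigma X\to\Sigma FX$ be the natural isomorphism in $h\cD$
transported from $\Phi$. Since $\Sigma\circ hF$ is an equivalence, there
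is a natural endomorphism $\varepsilon$ of the identity of $h\cD$ with
$\varepsilon_{\Sigma FX}=\phi_X\sigma_X$.

Let $X\xto fY\xto gZ\xto w\Sigma X$ be a cofibre sequence in $\cC$, and
let $FX\xto{Ff}FY\xto{g'}C\xto{w'}\Sigma FX$ be the cofibre sequence of
$Ff$. Apply $F$ to the two pushout squares defining the first sequence.
The universal property of pushouts gives the comparison map
$\kappa:C\to FZ$, with
$$
\kappa g'=Fg,\qquad (Fw)\kappa=\sigma_Xw' .
$$
On the other hand the triangle $(Ff,Fg,\phi_XFw)$ is distinguished. So
there is an isomorphism $e:FZ\to C$ with $e(Fg)=g'$ and
$w'e=\phi_XFw$. The map $k=\kappa e$ satisfies
$$
k(Fg)=Fg,\qquad(\phi_XFw)k=\varepsilon_{\Sigma FX}(\phi_XFw).
$$
Every distinguished triangle of $h\cD$ is isomorphic to one of the form
$(Ff,Fg,\phi_XFw)$, and $h\cD$ is deep. By Lemma \ref{epsilon} we get
$\varepsilon=\id$, that is, $\sigma=\phi^{-1}$.

Thus $(\id,\id,k)$ is an endomorphism of a distinguished triangle. By the
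five lemma $k$ is invertible, and hence so is $\kappa$. So $F$ preserves
cofibre sequences. It is therefore exact, and it is an equivalence
because $hF$ is.
\end{proof}

\section{Recovering the category of arrows}

\subsection{Arrows as ind-objects}\label{embedding}

Let $\cC$ be deep. Let $I$ be a set of representatives of the isomorphism
classes in $h\cC$. For $Z\in\cC$ consider the set of those $W\in I$ which
have $Z$ as a retract. Any finitely many of these sets intersect, so some
ultrafilter $\cU$ contains them all. Put
$$
\cB=\cC^\cU,\qquad
\cN=\{N\in\cB\mid[Z,N]=0\text{ for all }Z\in\cC\}.
$$
Thus $\cC$ and $\cN$ are stable subcategories of $\cB$.

\begin{Le}\label{separate}
For every $B\in\cB$ there is a map $B\to B'$ with fibre in $\cN$ such
that $[B',Z]\to[B,Z]$ is zero for all $Z\in\cC$.
\end{Le}

\begin{proof}
Write $B=(B_W)_{W\in I}$ and choose $W$-separating maps $B_W\to B'_W$.
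For a fixed $Z$ they are $Z$-separating whenever $Z$ is a retract of $W$.
This holds on a set in $\cU$.
\end{proof}

Let $L$ be the localization of $\Ind(\cB)$ which kills $\Ind(\cN)$. For
$Y\in\cB$ it is given by the filtered colimit
\begin{equation}\label{L}
LY=\colim_{(N\to Y)\in\cN_{/Y}}Y/N .
\end{equation}
The fibre $KY$ of $Y\to LY$ lies in $\Ind(\cN)$, and $\map(M,LY)=0$ for
all $M\in\Ind(\cN)$. The functor $yLY$ is given by the morphisms in the
Verdier quotient of triangulated categories,
\begin{equation}\label{verdier}
yLY\cong\Hom_{h\cB/h\cN}(-,Y);
\end{equation}
see for example \cite[Theorem I.3.3]{NS}.

\begin{Le}\label{homs}
Let $X,Y\in\cC$.
\begin{itemize}
\item[i)] The map $\map(X,Y)\to\map(X,LY)$ is an equivalence.
\item[ii)] $\map(LY,X)=0$.
\item[iii)] The stable subcategory $\cE\subset\Ind(\cB)$ generated by
$\cC$ and $L\cC$ is tame.
\end{itemize}
\end{Le}

\begin{proof}
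The object $X$ is compact and has no nonzero maps to $\cN$. So
$\map(X,KY)=0$, which gives i).

Given $N\to Y$ with $N\in\cN$, apply Lemma \ref{separate} to $B=Y/N$. The
fibre $N'$ of $Y\to B'$ is an extension of two objects of $\cN$. So
$B\to B'=Y/N'$ is a transition map in \eqref{L}, and it induces zero on
$[-,\Sigma^nX]$ for all $n$. Thus the systems $([Y/N,\Sigma^nX])$ are
zero as pro-groups. Hence $(LY,X)$ is tame, and ii) follows from Lemma
\ref{inverse} iii).

The pairs $(X,Y)$ and $(X,LY)$ are tame by i) and Hom-finiteness. The
pair $(LX,LY)$ is tame because $[X/N,\Sigma^nLY]\cong[X,\Sigma^nLY]$ is
finite for $N\in\cN$. Now iii) follows from Lemma \ref{tame}.
\end{proof}

\begin{Pro}\label{E}
The exact functor
$$
E:\cC^{[1]}\to\Ind(\cB),\qquad E(X\to Y)=Y\times_{LY}LX,
$$
is an equivalence onto $\cE$, and $Ec$ is the inclusion of $\cC$.
\end{Pro}

\begin{proof}
We have $E(cX)=X$, $E(X\to0)=LX$ and $E(0\to X)=KX$. By \ref{arrows} it
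suffices to check that $\map(a,b)\to\map(Ea,Eb)$ is an equivalence in the
following four cases.

If $b=cY$ and $a=cX$, this is the full faithfulness of
$\cC\to\Ind(\cB)$. If $b=cY$ and $a=(X\to0)$, the source is zero, and the
target $\map(LX,Y)$ is zero by Lemma \ref{homs} ii). If $b=(Y\to0)$ and
$a=cX$, the map is the equivalence of Lemma \ref{homs} i). If
$b=(Y\to0)$ and $a=(0\to X)$, the source is zero and so is the target
$\map(KX,LY)$.

So $E$ is fully faithful. Its essential image is the stable subcategory
generated by the objects $X$ and $LX$, which is $\cE$.
\end{proof}

\subsection{Extension to arrows and cubes}

\begin{The}\label{onestep}
Let $\cC$ be deep and let $\cD$ be a stable $\infty$-category.
\begin{itemize}
\item[i)] For every exact equivalence $\Phi:h\cC\to h\cD$ there is an
exact equivalence $\Phi_1:h(\cC^{[1]})\to h(\cD^{[1]})$ such that the
arrow of $h\cD$ underlying $\Phi_1(a)$ is isomorphic to
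$\Phi a_0\to\Phi a_1$, naturally in $a$.
\item[ii)] Let $F,G:\cC\to\cD$ be equivalences. For every natural
transformation $\theta:hF\to hG$ there is a natural transformation
$\theta_1:h(F^{[1]})\to h(G^{[1]})$ whose value at $a$ has the components
$\theta_{a_0}$ and $\theta_{a_1}$.
\end{itemize}
\end{The}

\begin{proof}
i) Using the same ultrafilter, form $\cB'=\cD^\cU$ and $\cN'\subset\cB'$.
The exact equivalence $\Psi=\Phi^\cU:h\cB\to h\cB'$ carries $\cC$ to
$\cD$, and therefore $\cN$ to $\cN'$. So Lemma \ref{separate} holds for
$\cD\subset\cB'$. This lemma and Hom-finiteness are all that was used in
\ref{embedding}. Hence we also have a localization $L'$, a tame
subcategory $\cE'$ and an equivalence $E':\cD^{[1]}\to\cE'$.

For $Y\in\cC$ we have $\Psi_!yY\cong y\Phi Y$. By \eqref{verdier} we also
have $\Psi_!yLY\cong yL'\Phi Y$. Proposition \ref{transport} now gives an
exact equivalence $h\cE\to h\cE'$ which restricts to $\Phi$ on $h\cC$. By
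Proposition \ref{E} this is an exact equivalence
$\Phi_1:h(\cC^{[1]})\to h(\cD^{[1]})$ with $\Phi_1c\cong c\Phi$.

By uniqueness of the two adjoints of $c$ there are natural isomorphisms
$(\Phi_1a)_0\cong\Phi a_0$ and $(\Phi_1a)_1\cong\Phi a_1$, compatible
with the counit and the unit. The underlying arrow is the composite of
these two, as noted in \ref{arrows}. This proves i).

ii) Put $\hat F=\Ind(F^\cU)$ and $\hat G=\Ind(G^\cU)$. These equivalences
carry $\Ind(\cN)$ onto $\Ind(\cN')$, so they commute with the
localizations. Thus $\hat FE\simeq E'F^{[1]}$ and
$\hat GE\simeq E'G^{[1]}$. The transformation $\theta$ gives a natural
transformation
$$
y\hat F\cong(hF^\cU)_!\,y\xto{(\theta^\cU)_!}(hG^\cU)_!\,y\cong y\hat G .
$$
Since $yE'$ is fully faithful on $h(\cD^{[1]})$, its restriction along
$E$ comes from a natural transformation
$\theta_1:h(F^{[1]})\to h(G^{[1]})$. By construction
$(\theta_1)_{cX}=c(\theta_X)$. Naturality with respect to $ca_0\to a$ and
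$a\to ca_1$ shows that the components of $(\theta_1)_a$ are
$\theta_{a_0}$ and $\theta_{a_1}$.
\end{proof}

\begin{Co}\label{finite}
Let $\cC$ be deep, let $Q$ be a finite poset and let $x:Q\to\cC$ be a
diagram.
\begin{itemize}
\item[i)] For every exact equivalence $\Phi:h\cC\to h\cD$ there is a
diagram $z:Q\to\cD$ with $hz\cong\Phi\circ hx$.
\item[ii)] For $F$, $G$ and $\theta$ as in Theorem \ref{onestep} ii)
there is a morphism of diagrams $Fx\to Gx$ with components
$\theta_{x_q}$, $q\in Q$.
\end{itemize}
\end{Co}

\begin{proof}
The map $q\mapsto\{q'\mid q'\le q\}$ embeds $Q$ as a full subposet of the
cube of its subsets. Since $\cC$ has finite colimits, $x$ extends to this
cube by left Kan extension. So we may assume that $Q=[1]^n$.

We have $\cC^{[1]^{n+1}}=(\cC^{[1]^n})^{[1]}$, and all these
$\infty$-categories are deep by Proposition \ref{arrowdeep}. Applying
Theorem \ref{onestep} i) repeatedly gives exact equivalences
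$\Phi_n:h(\cC^{[1]^n})\to h(\cD^{[1]^n})$. We claim that the diagram in
$h\cD$ underlying $\Phi_nx$ is isomorphic to $\Phi\circ hx$, naturally in
$x$. Regard an $(n+1)$-cube $x$ as an arrow $x_0\to x_1$ of $n$-cubes.
The arrow of $h(\cD^{[1]^n})$ underlying $\Phi_{n+1}x$ is naturally
isomorphic to $\Phi_nx_0\to\Phi_nx_1$. So the claim for $n$, including
its naturality, gives the claim for $n+1$. This proves i). Part ii)
follows in the same way from Theorem \ref{onestep} ii).
\end{proof}

\section{The proof of the main theorem and applications}

\subsection{The main theorem}

We use the following result \cite{BK}, \cite[\S6.3.7]{Kerodon}. For every
small $\infty$-category $\cC$ there are a poset $P$ and a functor
$x:P\to\cC$ which is a \emph{localization}. This means that for each
$\infty$-category $\cX$ the restriction $\Fun(\cC,\cX)\to\Fun(P,\cX)$ is
fully faithful, and that its essential image consists of the functors
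which invert all arrows inverted by $x$.

\begin{The}\label{main}
Let $\cC$ and $\cD$ be stable $\infty$-categories, and suppose that $\cC$
or $\cC\op$ is deep.
\begin{itemize}
\item[i)] For every exact equivalence $\Phi:h\cC\to h\cD$ there are an
equivalence $F:\cC\to\cD$ and an isomorphism $hF\cong\Phi$ compatible
with suspension.
\item[ii)] For equivalences $F,G:\cC\to\cD$, every natural transformation
$hF\to hG$ is induced by a natural transformation $F\to G$.
\end{itemize}
In particular $F\mapsto hF$ is a bijection from equivalence classes of
equivalences $\cC\to\cD$ to isomorphism classes of exact equivalences
$h\cC\to h\cD$.
\end{The}

\begin{proof}
Passing to opposite categories if necessary, we may assume that $\cC$ is
deep. In both parts $\cD$ is then Hom-finite. Choose a localization
$x:P\to\cC$ with $P$ a poset.

i) By Corollary \ref{finite} i) and Lemma \ref{compact} i) there is a
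diagram $z:P\to\cD$ with $hz\cong\Phi\circ hx$. It inverts every arrow
inverted by $x$, since this can be checked in $h\cD$. Hence $z\simeq Fx$
for a functor $F:\cC\to\cD$. The universal property of $x$, applied to
$\cX=h\cD$, turns the isomorphism $hF\circ hx\cong\Phi\circ hx$ into an
isomorphism $hF\cong\Phi$. Proposition \ref{exact} finishes the proof.

ii) Let $\theta:hF\to hG$. By Corollary \ref{finite} ii) and Lemma
\ref{compact} ii) there is a morphism $Fx\to Gx$ with components
$\theta_{x_p}$. It is the restriction of a natural transformation
$F\to G$. This transformation induces $\theta$, again by the universal
property of $x$ for $\cX=h\cD$.
\end{proof}

\begin{Co}\label{operations}
If $\cC$ or $\cC\op$ is deep, then every exact equivalence
$\Phi:h\cC\to h\cD$ carries $\Ch(\cC)$ to $\Ch(\cD)$, and
$\End(X)\simeq\End(\Phi X)$ as ring spectra for all $X\in\cC$. In
particular the triangulated category $h\cP_p$, with its object
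$H\bbF_p$, determines the ring spectrum $\End(H\bbF_p)$ of all higher
stable cohomology operations.
\end{Co}

\begin{proof}
A lift of $\Phi$ induces equivalences of endomorphism ring spectra and of
track categories. The latter respects the identification of the natural
systems with $[\Sigma-,-]$, because the lift is compatible with
suspension. For the last assertion use Proposition \ref{postdeep}.
\end{proof}

\subsection{Modules over ring spectra}\label{gamma}

We now pass from torsion objects to all objects. Let $\cC$ be a stable
$\infty$-category whose groups of morphisms are finitely generated
$\Lambda$-modules, and put $\hat\Lambda=\lim_m\Lambda/m$. Define an exact
functor
$$
\Gamma:\cC\to\Ind(\cC_t),\qquad\Gamma X=\colim_m\Sigma^{-1}X/m,
$$
where the positive integers are ordered by divisibility. For $T\in\cC_t$
the spectrum $\map(T,X)$ is rationally trivial, so
$\map(T,\Gamma X)\simeq\map(T,X)$. Hence $y\Gamma X$ is the restriction
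of $[-,X]$ to $h\cC_t$. Furthermore
$$
\map(\Gamma X,\Gamma Y)\simeq\lim_m\map(X,Y)/m,\qquad
[\Gamma X,\Gamma Y]\cong[X,Y]\otimes_\Lambda\hat\Lambda .
$$
In particular $\End(\Gamma X)$ is the profinite completion of the ring
spectrum $\End(X)$. We denote this completion by a hat. Any pair
$(M,M')$ in $\Ind(\cC_t)$ is tame if the functor $yM'$ has finite values.
This applies to $M'=\Gamma Y$.

\begin{The}\label{rings}
Let $R$ be an admissible ring spectrum and let $\cD$ be a stable
$\infty$-category. Let $\Phi:h\Perf(R)\to h\cD$ be an exact equivalence,
and put $R'=\End(\Phi R)$.
\begin{itemize}
\item[i)] There is an equivalence of ring spectra $\hat R\simeq\hat R'$.
\item[ii)] If $\pi_iR$ is finite for all $i>0$ and $\pi_0R\otimes\bbQ$ is
semisimple, then $\Phi$ has a lift.
\end{itemize}
\end{The}

\begin{proof}
Put $\cC=\Perf(R)$. By Proposition \ref{perfdeep} and Theorem \ref{main}
the restriction of $\Phi$ to torsion objects has a lift
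$F_t:\cC_t\to\cD_t$. Put $\hat F=\Ind(F_t)$. For $X\in\cC$ and
$T\in\cC_t$ we have isomorphisms
$$
[F_tT,\hat F\Gamma X]\cong[T,X]\cong[\Phi T,\Phi X]
\cong[F_tT,\Gamma\Phi X].
$$
They are natural in $T$ and $X$ and compatible with suspension. By Lemma
\ref{tame} they are induced by isomorphisms
$$
\theta_X:\hat F\Gamma X\to\Gamma\Phi X
$$
in $h\Ind(\cD_t)$, natural in $X\in h\cC$ and compatible with suspension.
Now $\hat F$ and $\theta_R$ give
$$
\hat R=\End(\Gamma R)\simeq\End(\Gamma\Phi R)=\hat R',
$$
which proves i). By naturality of $\theta$, this equivalence extends the
isomorphism $\pi_0R\cong\pi_0R'$ given by $\Phi$.

Assume the hypotheses of ii). The map $R\to\hat R$ is bijective on
$\pi_i$ for $i>0$. So $R$ is the pullback of ring spectra
$\hat R\times_{H\pi_0\hat R}H\pi_0R$. The same holds for $R'$, which has
the same homotopy groups. We obtain an equivalence of ring spectra
$R\simeq R'$ compatible with $\hat R\simeq\hat R'$.

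Like $h\cC$, the category $h\cD$ is idempotent complete and is generated
as a thick subcategory by one object, here $\Phi R$. So
$\cD\simeq\Perf(R')$. An exact functor from $\Perf(R)$ to an idempotent
complete stable $\infty$-category is the same as an object $X$ together
with a map of ring spectra $R\to\End(X)$. We therefore get an equivalence
$F:\cC\to\cD$ with $FR=\Phi R$, and an equivalence of exact functors
$\Gamma F\simeq\hat F\Gamma$ which is $\theta_R^{-1}$ at $R$. Composing
it with $\theta$ gives natural isomorphisms
$$
\theta'_X\in[\Gamma FX,\Gamma\Phi X]=[FX,\Phi X]\otimes_\Lambda\hat\Lambda,
$$
compatible with suspension, with $\theta'_R=\id$. It remains to show that
$\theta'_X$ lies in $A=[FX,\Phi X]$.

For $Y\in\cD$ write $\pi_nY=[\Sigma^n\Phi R,Y]$. Every element of
$\pi_nFX$ is the image under $F$ of a map $\Sigma^nR\to X$. By naturality
with respect to these maps, $\theta'_X$ carries $\pi_nFX$ into
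$\pi_n\Phi X$, both being regarded as subgroups of their completions. Put
$$
B=\bigoplus_n\Hom_\Lambda(\pi_nFX,\pi_n\Phi X),
$$
the sum over the finitely many $n$ with $\pi_nFX\otimes\bbQ\ne0$. We have
shown that the image of $\theta'_X$ in $B\otimes_\Lambda\hat\Lambda$ lies
in $B$. The ring spectrum $R'\otimes\bbQ$ is discrete and semisimple, so
$A\otimes\bbQ\to B\otimes\bbQ$ is injective. Since $\hat\Lambda/\Lambda$
is a rational vector space, the map
$A\otimes_\Lambda\hat\Lambda/\Lambda\to
B\otimes_\Lambda\hat\Lambda/\Lambda$ is injective too. Hence
$\theta'_X\in A$.

The maps $\theta'_X:FX\to\Phi X$ are natural because $h\Gamma$ is
faithful. They are invertible because $\hat\Lambda$ is faithfully flat
over $\Lambda$. Thus $hF\cong\Phi$.
\end{proof}

For example, $h\Perf(BP)$ is not exactly equivalent to the homotopy
category of any $\bbZ$-linear stable $\infty$-category. Otherwise $BP/p$
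would be an $H\bbZ$-module by part i), contrary to \eqref{lin}. By
contrast, for fixed $n$ and large $p$ the homotopy category of
$BP\langle n\rangle$-modules is exactly equivalent to the derived
category of its coefficient ring \cite{PP}.

\subsection{The stable homotopy category}

\begin{Co}\label{rigid}
Let $G$ be a finite group and let $\cD$ be a presentable stable
$\infty$-category. For every exact equivalence $\Phi:h\Sp^G\to h\cD$
there is an equivalence $\Sp^G\simeq\cD$ which induces $\Phi$ on compact
objects, up to natural isomorphism. The same holds for modules over any
ring spectrum as in Theorem \ref{rings} ii).
\end{Co}

\begin{proof}
Compactness and compact generation can be read off from the triangulated
homotopy category \cite[\S1.4.4]{HA}. So $\cD$ is the ind-completion of
its subcategory of compact objects, and $\Phi$ restricts to an exact
equivalence on compact objects. Apply Theorem \ref{rings} ii), using
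Example \ref{admissible} for $R_G$, and pass to ind-completions.
\end{proof}

For the trivial group this contains Schwede's theorem \cite{Schwede} for
presentable models. The fact that the \emph{given} equivalence lifts has
the following consequence.

\begin{Co}\label{sphere}
Let $\cT$ be the homotopy category of finite spectra.
\begin{itemize}
\item[i)] Every exact self-equivalence of $\cT$ is isomorphic to
$\Sigma^n$ for a unique $n\in\bbZ$.
\item[ii)] Every natural transformation $\theta_X:\Sigma^nX\to X$ on
$\cT$ is of the form $\alpha\wedge X$ for a unique
$\alpha\in\pi_n\bbS$.
\end{itemize}
\end{Co}

\begin{proof}
Put $\cC=\Perf(\bbS)$. Exact functors out of $\cC$, and natural
transformations between them, are determined by their values at $\bbS$.

i) By Theorem \ref{rings} ii) the self-equivalence is isomorphic to
$X\wedge-$ for an invertible finite spectrum $X$. Such an $X$ has
homology $\bbZ$ concentrated in one degree, so it is a sphere.

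ii) By Theorem \ref{main} ii) the restriction of $\theta$ to torsion
spectra lifts to a natural transformation $\Sigma^n\to\id$ on $\cC_t$.
Extend it to a natural transformation $\tilde\theta$ on $\Ind(\cC_t)$.
Then $\tilde\theta\Gamma$ is a transformation of exact functors out of
$\cC$. So $\tilde\theta_{\Gamma X}=\tilde\theta_{\Gamma\bbS}\wedge X$.

Let $u:T\to X$ be a map with $T$ torsion, regarded also as a map
$T\to\Gamma X$. By naturality, composing $\Sigma^nu$ with either
$\tilde\theta_{\Gamma X}$ or $\Gamma(\theta_X)$ gives $u\theta_T$. By
Lemma \ref{tame} we conclude that
$\tilde\theta_{\Gamma X}=\Gamma(\theta_X)$ for all $X$. Hence
$\Gamma(\theta_X)=\Gamma(\theta_\bbS\wedge X)$. Since $h\Gamma$ is
faithful, $\theta_X=\theta_\bbS\wedge X$.
\end{proof}

\end{document}
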